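\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Sharp coming up from $-\infty$ for KPZ via total positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the KPZ equation on a torus of length $L\ge1$, simultaneously for all initial conditions. The largest increment over a distance $\ell$ that a solution can have at time $t$ is $\ell(L-\ell)/(2t)$, up to an error of order $\sqrt\ell$ with Gaussian tails, uniformly in $t$, $\ell$ and $L$. We also give lower and upper bounds for the solution itself with the same leading term. We deduce that the mixing time is of order $L^{3/2}$ and that solutions synchronize at an exponential rate of order $1/L$.
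\end{abstract}

\section{Introduction}

Consider the Kardar--Parisi--Zhang (KPZ) equation
\[
\partial_t h=\tfrac12\partial_x^2h+\tfrac12|\partial_xh|^2+\xi,\qquad h(0)=\bar h,\qquad x\in\T_L=\R/L\Z,
\]
with space-time white noise $\xi$ and $L\ge1$. We use the Cole--Hopf solution, for which $w=e^h$ solves the It\^o equation $\partial_tw=\frac12\partial_x^2w+w\xi$. It agrees with the pathwise solution of \cite{Hai,GP1} up to a deterministic multiple of $t$.

Perkowski and Villanueva Mariz \cite{PV} proved two almost sure bounds for $L=1$. If $\bar h\ge0$ on $[-\varepsilon,\varepsilon]$, then $h(t,x)\ge\log\varepsilon-C(1+1/t)$ for $t\le T$. For arbitrary $\bar h$ and $\alpha<1/2$, one has $|h(t,x)-h(t,0)|\le C(t)|x|^\alpha$. The constants are random and do not depend on $\bar h$, but neither their tails nor the growth of $C(t)$ as $t\to0$ are determined. Related results on a fixed torus include the Green's function estimates of \cite{GK1}, the oscillation bounds of \cite{KKM} and exponential synchronization \cite{Ros}. On the line, \cite{AJRS} compares the Green's function with the heat kernel on bounded time intervals. The optimal dependence on $L$ was obtained for the variance of the stationary solution, in a range of times, in \cite{DGK}.

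The unforced equation shows what to aim for. If $\xi=0$, then $h(t)=\log p_t*e^{\bar h}$, where $p_t$ is the heat kernel on $\R$, and $h(t,x)+x^2/(2t)$ is convex in $x$. Comparing the values at $0$, $\ell$ and $L$ gives
\begin{equation}\label{det}
|h(t,\ell)-h(t,0)|\le\frac{\ell(L-\ell)}{2t},\qquad 0\le\ell\le L.
\end{equation}
With noise the Brownian bridge is invariant, so increments of order $\sqrt\ell$ are unavoidable. We show that these two effects account for everything, at all scales. With all suprema taken over continuous initial conditions driven by the same noise, put
\begin{align*}
\mathcal E_t&=\sup_{\bar h,x}\Big|h(t,x)+\frac t{24}-\log p_t*e^{\bar h}(x)\Big|,&
\omega_t(\ell)&=\sup_{\bar h}|h(t,\ell)-h(t,0)|,\\
\Omega_t&=\sup_{\bar h}\osc h(t),&
\Delta_t&=\sup_{\bar h_1,\bar h_2}\osc\big(h_1(t)-h_2(t)\big),
\end{align*}
where $\osc=\max-\min$. Let $d(t)$ be the supremum over $\bar h$ of the total variation distance between the law of $h(t,\cdot)-h(t,0)$ and that of the Brownian bridge on $[0,L]$.

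\begin{theorem*}
There are universal constants $c,C>0$ such that the following holds for every $L\ge1$.
\begin{enumerate}[i.]
\item For $t\le L^{3/2}$ and $s>0$, with $\chi=t^{1/4}\vee t^{1/3}$,
\[
\Prob(\mathcal E_t>s)\le C\frac{L^2}{\chi^4}\exp\Big(-c\,\frac{s^2\wedge s^{3/2}}{\sqrt t}\Big).
\]
For $t\ge L^{3/2}$, the same supremum with $\frac t{24}+\frac t{2L}$ in place of $\frac t{24}$ has second moment at most $Ct/\sqrt L$.
\item For all $t>0$, $0<\ell\le L/2$ and $u>0$,
\[
\Prob\Big(\Big|\omega_t(\ell)-\frac{\ell(L-\ell)}{2t}\Big|>u\sqrt\ell\Big)
+\Prob\Big(\Big|\Omega_t-\frac{L^2}{8t}\Big|>u\sqrt L\Big)\le Ce^{-cu^2}.
\]
\item Almost surely, for every $T$ there is $K=K(T,L,\xi)<\infty$ such that for all $\bar h$, $t\in(0,T]$, $x\in\T_L$ and $0<\ell\le L/2$,
\begin{align}
|h(t,x)-\log p_t*e^{\bar h}(x)|&\le Kt^{1/4}\sqrt{\log(2+1/t)},\label{path1}\\
|h(t,x+\ell)-h(t,x)|&\le\frac{\ell(L-\ell)}{2t}+K\sqrt{\ell\log(2+1/\ell)}.\label{path2}
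\end{align}
\item For all $t>0$,
\[
\Prob(\Delta_t>e^{-ct/L})\le Ce^{-ct/L^{3/2}},\qquad
1-Ce^{-cL^{3/2}/t}\le d(t)\le Ce^{-ct/L^{3/2}}.
\]
Almost surely $t^{-1}\log\Delta_t\to-\kappa_L$, where $\kappa_L$ is deterministic and $c/L\le\kappa_L\le C/L$.
\end{enumerate}
\end{theorem*}

For $L=1$, part iii contains the theorem of \cite{PV}. Indeed, if $\bar h\ge0$ on $[-\varepsilon,\varepsilon]$, then \eqref{path1} gives
\[
h(t,x)\ge\log\varepsilon-\frac{(|x|\vee\varepsilon)^2}{2t}-\frac12\log(2\pi t)-Kt^{1/4}\sqrt{\log(2+1/t)},
\]
so the random coefficient of $1/t$ becomes $1/8$. In \eqref{path2} the H\"older modulus is replaced by L\'evy's, which the stationary solution shows to be optimal. The same solution shows that $\omega_t(\ell)$ dominates the absolute value of a centred Gaussian of variance at least $\ell/2$. Hence the tails in ii cannot be improved except for the constants, and $\E\,\omega_t(\ell)\asymp\ell L/t+\sqrt\ell$ in the whole range. Note that $e^{\Omega_t}$ is the best constant in the Harnack inequality $\sup w(t)\le e^{\Omega_t}\inf w(t)$.

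Part iv says that the mixing time is of order $L^{3/2}$. Schmid and Sly \cite{SS} proved this for TASEP on the circle; for ASEP it is recorded as a conjecture in \cite{ACS}. For the KPZ equation, the best dependence on $L$ that we know of is the diffusive relaxation time $O(L^2)$ given by \cite{GP2}.

Unlike the argument of \cite{PV}, which is deterministic given the enhanced noise, ours uses the law of $\xi$ throughout. The main step is a Gaussian bound for the increments of the logarithm of the Green's function. On the line, increment bounds come from the Brownian Gibbs property \cite{CGH}, which is not available on the torus. We use instead comparison with stationary solutions, a method due to \cite{BQS,CP}; see \cite{BBS} for its use in proving coalescence. It requires one-point tail bounds. We transfer the upper tail from the line by Kahane's inequality \cite{Kah}, and obtain the lower tail from Ehrhard's inequality as in \cite{PaV} (see \cite{LX} for polymers). The use of Birkhoff's contraction theorem for synchronization follows \cite{Ros}.

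\paragraph{Structure of the paper}
Section 2 contains the estimates on the Green's function and the first half of i (Theorem \ref{thm:lower}). In Section 3 we find a substitute for the convexity behind \eqref{det}, and prove ii (Theorem \ref{thm:mod}), the rest of i (Corollary \ref{cor:long}) and iii (Theorem \ref{thm:path}). Section 4 proves iv.

\subsection{Preliminaries and notation}

The constants $c,C>0$ are universal and may change from line to line. We write $\|\cdot\|_q$ for the norm of $L^q(\Prob)$, and
\[
\tau=L^{3/2},\qquad \chi=t^{1/4}\vee t^{1/3},\qquad \psi(s)=t^{-1/2}(s^2\wedge s^{3/2}).
\]
Then $\psi(\chi)=1$ and $u^{3/2}\psi(s)\le\psi(us)\le u^2\psi(s)$ for $u\ge1$. Thus a tail bound $Ce^{-c\psi(s)}$ follows from a bound $Ce^{-cs^2/\chi^2}$, and it survives multiplying the variable by $C$ or shifting it by $C\chi$. For $t\le\tau$ we have
\[
\chi^2\le L,\qquad t/L\le\chi,\qquad L^2/t\ge1\vee\chi.
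\]

We extend $\xi$ and $\bar h$ periodically to $\R$. Let $G_{s,t}(x,y)$ be the value at $(t,x)$ of the solution of the stochastic heat equation on $\R$ started from $\delta_y$ at time $s$. Put $Z_{s,t}(x,y)=\sum_kG_{s,t}(x,y+kL)$, and omit $s$ when $s=0$. Then
\[
e^{h(t,x)}=\int_\R G_t(x,y)e^{\bar h(y)}\dd y=\int_{\T_L}Z_t(x,y)e^{\bar h(y)}\dd y .
\]
We normalize $G$ by setting
\[
\hat G_t(x,y)=\frac{G_t(x,y)}{p_t(x-y)},\qquad X_t(x,y)=\log\hat G_t(x,y)+\frac t{24}.
\]
We use the following standard facts; see \cite{AJRS} for the line and \cite{GK2,CGS} for the construction with periodic noise.
\begin{enumerate}[(G1)]
\item $G$ and $Z$ are continuous and positive, satisfy the Chapman--Kolmogorov equation, and are independent over disjoint time intervals. Also $G_t(x+L,y+L)=G_t(x,y)$.
\item $\hat G_t(x,y)$ is the $L^2$ limit as $\epsilon\to0$ of $\int e^{H(b)-\frac12\E H(b)^2}P(\mathrm db)$. Here $P$ is the law of the Brownian bridge from $(0,y)$ to $(t,x)$, and $H(b)=\int_0^t(p_\epsilon*\xi)(s,b_s)\dd s$.
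\item The law of the field $(X_t(x+a+vt,y+a))_{t,x,y}$ does not depend on $a,v\in\R$. In particular $X_t$ is stationary on $\R^2$. Its law is also invariant under $(x,y)\mapsto(-x,-y)$ and $(x,y)\mapsto(y,x)$.
\item For $x\le x'$, the ratio $G_t(x',y)/G_t(x,y)$ is nondecreasing in $y$.
\end{enumerate}
Property (G3) expresses the invariance of $\xi$ under shears and reflections. Property (G4) is total positivity of order two, a consequence of the Karlin--McGregor formula \cite{KM}. By (G1), $\log Z_t(\cdot,y)$ is a uniform limit of solutions with smooth initial data, so it may be used as a competitor in all our suprema.

Let $B$ be a Brownian bridge on $[0,L]$, extended periodically and independent of $\xi$. Both $B(z+\cdot)-B(z)$ and $B(-\cdot)$ have the law of $B$. For $\theta>0$ let $S_\theta=\sup_{y\in\R}(B(y)-\theta|y|)$. The supremum is attained in $[-L,L]$, so the formula for the maximum of a bridge gives
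\begin{equation}\label{bridge}
\Prob(S_\theta>s)\le2e^{-2\theta s},\qquad\text{and hence}\qquad
\Prob\Big(\sup_{|y|\le a}B(y)>s\Big)\le2e^{-s^2/(2a)}.
\end{equation}
For $\theta\in\R$ put $U^\theta(x)=\int_\R G_t(x,y)e^{B(y)+\theta y}\dd y$, and put $F=\int_\R G_t(0,y)\dd y$. The next theorem collects the deeper results that we quote.

\begin{theorem}\label{known}
Let $t>0$ and $L\ge1$.
\begin{enumerate}[i.]
\item \textup{(\cite{FQ,CGS})} $\log(U^\theta(x)/U^\theta(0))=W^\theta(x)+\theta x$, where $W^\theta$ has the law of $B$.
\item \textup{(\cite{BD,BGK})} $\E\log U^0(0)=-\frac{tL}2\,\E\big[(\int_0^Le^B)^{-2}\big]=-\frac t{24}-\frac t{2L}$.
\item \textup{(\cite[Section 3 and Theorem 4.1]{DGK})} $\operatorname{Var}\log U^0(0)\le C(L+t/\sqrt L)$.
\item \textup{(\cite{CGS}, main theorem with two slopes, rescaled)} For $\theta>0$, the bridges defining $U^\theta$ and $U^{-\theta}$ can be coupled, independently of $\xi$, so that modulo additive constants $\log(U^\theta/U^{-\theta})$ has the law of
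\[
x\mapsto\log\int_x^{x+L}e^{\sqrt2B(y)+2\theta y}\dd y .
\]
\item \textup{(\cite[Theorems 1.4 and 1.11]{CG})} Let $Y^\infty$ be $F$ or $\hat G_t(0,0)$, defined with non-periodic white noise. For $t\ge1$ and $s>0$,
$\Prob(\log Y^\infty+t/24>s)\le Ce^{-cs^{3/2}/\sqrt t}$.
\end{enumerate}
\end{theorem}

The following lemma is a form of the small deviation inequality of \cite{PaV}.

\begin{lemma}\label{ehr}
Let $Y$ be a limit in probability of integrable variables $\int e^{H(b)}\nu(\mathrm db)$, with $H$ a Gaussian field and $\nu$ a deterministic positive measure. If $\Prob(|\log Y-m|<a)\ge4/5$, then $\Prob(\log Y<m-ua)\le e^{-cu^2}$ for $u\ge1$.
\end{lemma}

\begin{proof}
Conditioning on finitely many Gaussian coordinates, we write $\log Y$ as a limit in probability, in $[-\infty,\infty)$, of convex functions $V_n$ of Gaussian vectors. Let $\Phi$ be the normal distribution function and $z=\Phi^{-1}(3/4)$. By Ehrhard's inequality \cite{Ehr}, $f(s)=\Phi^{-1}(\Prob(V_n\le m+s))$ is concave. For large $n$ we have $f(a)\ge z$ and $f(-a)\le-z$, so $f(-ua)\le-uz$. Now let $n\to\infty$.
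\end{proof}

\section{Lower bound}

\subsection{Warm-up: The case of short times}

For short times the chaos expansion gives what we need.

\begin{lemma}\label{short}
For $t\le L^2$ and $q\ge2$, we have $\|\hat G_t(0,0)\|_q\le e^{C(q\sqrt t+q^2t)}$. For $t\le1$, $0<u\le t^{-1/4}$ and $\ell>0$,
\[
\Prob\big(|X_t(0,0)|>ut^{1/4}\big)+\Prob\big(|X_t(\ell,0)-X_t(0,0)|>u\sqrt\ell\big)\le Ce^{-cu^2}.
\]
\end{lemma}

\begin{proof}
Let $M_t(\ell)$ be $\E[\hat G_t(\ell,0)\hat G_t(0,0)]$ computed for the noise $\sqrt q\,\xi$. This change of noise multiplies the $n$th chaos by $q^{n/2}$, so hypercontractivity gives
\begin{gather*}
\|\hat G_t(0,0)\|_q^2\le M_t(0),\qquad \|\hat G_t(0,0)-1\|_q^2\le M_t(0)-1,\\
\|\hat G_t(\ell,0)-\hat G_t(0,0)\|_q^2\le2(M_t(0)-M_t(\ell)).
\end{gather*}
By (G2), $M_t(\ell)$ is the mean of $e^{q\Lambda_t}$, where $\Lambda$ is the occupation density at $L\Z$ of the difference of two independent bridges, going from $0$ to $\ell$. Since $e^{q\Lambda_t}=1+q\int_0^te^{q\Lambda_r}\dd\Lambda_r$,
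\begin{equation}\label{renew}
M_t(\ell)=1+q\sum_k\int_0^tM_r(kL)\,p_v(kL-\ell r/t)\dd r,\qquad v=\frac{2r(t-r)}t .
\end{equation}
We have $M_r(kL)\le M_r(0)$ by Cauchy--Schwarz, and $\sum_kp_v(kL)\le Cv^{-1/2}$ since $v\le L^2$. So $m(t)=M_t(0)/\sqrt t$ satisfies $m(t)\le t^{-1/2}+Cq\int_0^t(t-r)^{-1/2}m(r)\dd r$, order by order in $q$. Iteration gives
\[
M_t(0)\le\sum_{n\ge0}\frac{\sqrt\pi\,(Cq\sqrt t)^n}{\Gamma(\frac{n+1}2)}\le e^{C(q\sqrt t+q^2t)},
\]
which proves the first claim.

Now let $t\le1$ and $q\sqrt t\le2$, so that $M_t(0)-1\le Cq\sqrt t$. We claim that $M_t(0)-M_t(\ell)\le Cq\ell$. For $\ell\ge1/2$ this follows from $M_t(\ell)\ge1$. For $\ell\le1/2$ we subtract two instances of \eqref{renew}. Since $v\ge r\wedge(t-r)$, the term $k=0$ contributes at most $Cq\int_0^\infty r^{-1/2}(1\wedge\ell^2/r)\dd r\le Cq\ell$. By the mean value theorem each other term contributes at most $Cq\ell e^{-ck^2}$. This proves the claim.

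Markov's inequality with $q=cu^2$ now gives the asserted tail bounds for $\hat G_t-1$ in place of $X_t$; they are trivial if $cu^2<2$. In particular $\Prob(\hat G_t(0,0)<1/2)\le Ce^{-c/\sqrt t}\le Ce^{-cu^2}$. We conclude because $\log$ is Lipschitz on $[1/2,\infty)$ and $t/24\le t^{1/4}$.
\end{proof}

\subsection{The case of times up to $L^{3/2}$}

In this subsection $t\le\tau$ is fixed, and we often drop it from the notation.

\subsubsection{One-point tails}

\begin{lemma}\label{tails}
Let $Y$ be $F$ or $\hat G(0,0)$, and let $V=\log U^0(0)+t/24$. For $s>0$,
\[
\Prob(\log Y+t/24>s)\le Ce^{-c\psi(s)},\qquad \Prob(V<-s)\le Ce^{-c\psi(s)}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{mgf}
\E(e^{t/24}Y)^q\le Ce^{C(q^2\sqrt t+q^3t)}\qquad\text{for all }q>0.
\end{equation}
By (G3) and Minkowski's inequality, $\|F\|_q\le\|\hat G(0,0)\|_q$ for $q\ge1$. So if $t\le1$ or $q\ge1$, then \eqref{mgf} follows from Lemma \ref{short} with exponent $q\vee2$.

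Let $t\ge1$ and $q<1$. The field $H$ of (G2) has covariance
\[
\E[H(b)H(b')]=\sum_k\int_0^tp_{2\epsilon}(b_s-b'_s+kL)\dd s .
\]
For non-periodic noise only the term $k=0$ is present, so the covariance is pointwise smaller. Kahane's inequality \cite{Kah} says that the mean of a concave function of $\int e^{H-\frac12\E H^2}\dd P$ decreases when the covariance increases pointwise. Letting $\epsilon\to0$ gives $\E Y^q\le\E(Y^\infty)^q$. Integrating the tail in Theorem \ref{known}.v gives $\E(e^{t/24}Y^\infty)^q\le Ce^{Cq^3t}$, and \eqref{mgf} is proved. Markov's inequality with $q=c(s\wedge\sqrt s)/\sqrt t$ yields the first claim.

Next we show that $\E|V|\le C\chi$. If $t\ge1$, take $\theta=1/\chi$ in
\[
U^0(0)\le e^{S_\theta}\int G(0,y)(e^{\theta y}+e^{-\theta y})\dd y .
\]
By (G3), $\int G(0,y)e^{\pm\theta y}\dd y$ has the law of $e^{\theta^2t/2}F=e^{\chi/2}F$. Hence $\E V_+\le C\chi$ by \eqref{bridge} and the first claim. Also $\E V=-t/(2L)\ge-\chi$ by Theorem \ref{known}.ii, so $\E|V|\le C\chi$.

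If $t\le1$, put $v=\log U^0(0)$. Then $\E e^v\le\int p_t(y)e^{|y|/2}\dd y\le1+C\sqrt t$ and $\E v\ge-t$. Therefore $\E[v^2\wedge|v|]\le C\,\E[e^v-1-v]\le C\sqrt t$, and again $\E|V|\le C\chi$.

Lemma \ref{ehr} applies to $U^0(0)$, with the Gaussian field built from $\xi$ and $B$. It gives $\Prob(V<-s)\le Ce^{-cs^2/\chi^2}$, which implies the second claim.
\end{proof}

\subsubsection{Comparison with stationary solutions}

Define probability measures $Q_x^\theta(\mathrm dy)=G(x,y)e^{B(y)+\theta y}\dd y/U^\theta(x)$. By (G4), $Q_x^\theta([y_0,\infty))$ is nondecreasing in $x$ for every $y_0$, and for $x\le x'$
\begin{equation}\label{compare}
\frac{U^\theta(x')}{U^\theta(x)}=\int\frac{G(x',y)}{G(x,y)}\,Q_x^\theta(\mathrm dy)\ge\frac{G(x',y_0)}{G(x,y_0)}\,Q_x^\theta([y_0,\infty)).
\end{equation}

\begin{lemma}\label{exit}
Let $s\ge1$, $a=\sqrt{st}$ and $x,\theta\in\R$. Outside an event of probability $Ce^{-c\psi(s)}$, each of the half-lines $(-\infty,x+\theta t-a)$ and $(x+\theta t+a,\infty)$ has $Q_x^\theta$-measure at most $e^{-s/4}$.
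\end{lemma}

\begin{proof}
With $z=x+\theta t$, the density of $Q_x^\theta$ at $z+y$ is proportional to
\[
p_t(y)\,\hat G(x,z+y)\,e^{B(z+y)-B(z)}.
\]
The law of this function of $y$ does not depend on $x,\theta$ and is invariant under reflection. So it suffices to treat the left half-line with $x=0$ and $\theta=a/t$. Then $\theta^2t=s$, and $\log U^\theta(0)=s/2+B(a)+V'-t/24$ with $V'$ distributed as $V$. Since $Q_0^\theta((-\infty,0))\le e^{S_\theta}F/U^\theta(0)$,
\[
\log Q_0^\theta((-\infty,0))\le-\frac s2+S_\theta-B(a)+\Big(\log F+\frac t{24}\Big)-V'.
\]
We have $\theta s=s^2/a=\psi(s)$. By \eqref{bridge} and Lemma \ref{tails}, each of the four random terms exceeds $s/16$ with probability at most $Ce^{-c\psi(s)}$.
\end{proof}

\begin{proposition}\label{key}
For $t\le\tau$ and all $s,u,\ell>0$,
\begin{align}
\Prob(|X_t(0,0)|>s)&\le Ce^{-c\psi(s)},\label{one}\\
\Prob(|X_t(\ell,0)-X_t(0,0)|>u\sqrt\ell)&\le Ce^{-cu^2}.\label{incr}
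\end{align}
For every square $S\subset\R^2$ of side $\ell$,
\begin{equation}\label{square}
\Prob(\osc_SX_t>u\sqrt\ell)\le Ce^{-cu^2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $s\ge1$ and $\theta=\sqrt{s/t}$. By Lemma \ref{exit} and \eqref{compare} with $x=y_0=0$, outside an event of probability $Ce^{-c\psi(s)}$,
\begin{equation}\label{dom}
X(\ell,0)-X(0,0)\le W^\theta(\ell)+\theta\ell+\frac{\ell^2}{2t}+Ce^{-s/4}\qquad\text{for all }\ell\ge0.
\end{equation}

The upper tail in \eqref{one} is part of Lemma \ref{tails}. For the lower tail let $s\ge4$ and $a=\sqrt{st}$. Outside an event of probability $Ce^{-c\psi(s)}$ we have
\[
V\ge-s,\qquad Q_0^0([-a,a])\ge\tfrac14,\qquad \sup_{|y|\le a}B(y)\le s,\qquad \sup_{|y|\le a}X(0,y)\le X(0,0)+Cs .
\]
The last bound uses \eqref{dom}, \eqref{bridge} and the two reflections in (G3). On this event
\[
e^{-s}\le e^V\le4\int_{-a}^ap_t(y)e^{X(0,y)+B(y)}\dd y\le4e^{X(0,0)+Cs}.
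\]
This proves \eqref{one} for $s$ above a universal constant. Below that constant, \eqref{one} is trivial if $t\ge1$, and follows from Lemma \ref{short} at the level $s\wedge1$ if $t\le1$.

By (G3) the increment in \eqref{incr} has a symmetric law, so we only bound its upper tail. We may assume $u\ge1$ and, by Lemma \ref{short}, $u\ge t^{-1/4}$.

If $ut\le\ell^{3/2}$, put $s=u\sqrt\ell$. Then $s\ge u^{4/3}t^{1/3}\ge1$ and $\psi(s)\ge u^2$, so \eqref{one} suffices.

If $ut\ge\ell^{3/2}$, put $s=u^2t/\ell$. Again $s\ge u^{4/3}t^{1/3}\ge1$, and $\psi(s)=u^3t\ell^{-3/2}\ge u^2$. In \eqref{dom} we have
\[
\theta\ell=u\sqrt\ell,\qquad \frac{\ell^2}t\le u\sqrt\ell,\qquad e^{-s/4}\le\frac C{\sqrt s}=\frac{C\sqrt\ell}{u\sqrt t}\le Cu\sqrt\ell,
\]
and $W^\theta(\ell)$ is a centred Gaussian of variance at most $\ell$. This proves \eqref{incr}.

By (G3), $X$ therefore has sub-Gaussian increments for the metric $|x-x'|^{1/2}+|y-y'|^{1/2}$. Dudley's chaining bound gives \eqref{square}.
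\end{proof}

\subsubsection{Proof of the lower bound}

The lower bound comes together with the corresponding upper bound.

\begin{theorem}\label{thm:lower}
For $t\le\tau$ and $s>0$, we have $\Prob(\mathcal E_t>s)\le CL^2\chi^{-4}e^{-c\psi(s)}$. In particular,
\begin{equation}\label{tight}
\Prob(\mathcal E_t>u\sqrt L)\le Ce^{-cu},\qquad u>0.
\end{equation}
\end{theorem}

\begin{proof}
For $x\in[0,L]$ and $|y-x|\le L/2$, let $(\pi_k)_{k\in\Z}$ be the probability weights proportional to $p_t(x-y-kL)$. Comparing the kernels of $e^{h(t)}$ and $p_t*e^{\bar h}$ gives
\begin{equation}\label{weights}
\mathcal E_t\le\sup_{x,y}\Big|\log\sum_k\pi_ke^{X(x,y+kL)}\Big|,\qquad \pi_k\le e^{-m(k^2-|k|)/2},
\end{equation}
where $m=L^2/t\ge1\vee\chi$. For each $k$, the points $(x,y+kL)$ are covered by $CL^2\chi^{-4}$ squares of side $\chi^2$. Also $2\psi(s+\chi|k|)\ge\psi(s)+|k|$. By \eqref{one}, \eqref{square} and a union bound, outside an event of probability $CL^2\chi^{-4}e^{-c\psi(s)}$ we have $|X(x,y+kL)|\le s+\chi|k|$ for all $x,y,k$. Jensen's inequality then gives
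\[
\mathcal E_t\le s+\log\sum_k\pi_ke^{\chi|k|}\le s+\frac\chi m\log\sum_k\pi_ke^{m|k|}\le s+C\chi .
\]
This proves the first claim. For \eqref{tight}, use $\psi(u\sqrt L)\ge(u\sqrt L/\chi)^{3/2}$ for $u\ge1$.
\end{proof}

\section{Modulus of continuity}

\subsection{Warm-up: A substitute for convexity}

The function $h(t,x)+x^2/(2t)$ is no longer convex, but the three-point comparison behind \eqref{det} survives.

\begin{lemma}\label{three}
For every $\bar h$, $t>0$, $x\le x'\le x+L$ and $y_0\in\R$,
\[
e^{h(t,x')-h(t,x)}\le\frac{G_t(x',y_0)}{G_t(x,y_0)}\Big(1+\frac{G_t(x,y_0)}{G_t(x+L,y_0)}\Big).
\]
\end{lemma}

\begin{proof}
For all $y$ we have
\[
G_t(x',y)\le\frac{G_t(x',y_0)}{G_t(x,y_0)}\,G_t(x,y)+\frac{G_t(x',y_0)}{G_t(x+L,y_0)}\,G_t(x+L,y),
\]
since by (G4) the first term alone suffices for $y\le y_0$ and the second for $y\ge y_0$. Integrate against $e^{\bar h(y)}$ and use $h(t,x+L)=h(t,x)$.
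\end{proof}

With $x'=x+\ell$ and $y_0=x+L/2+st/L$, where $s\in\R$ is arbitrary, the lemma reads
\begin{multline}\label{harnack}
h(t,x+\ell)-h(t,x)\le\frac{\ell(L-\ell)}{2t}+\frac{\ell s}L+X_t(x+\ell,y_0)-X_t(x,y_0)\\
+\log\big(1+e^{X_t(x,y_0)-X_t(x+L,y_0)-s}\big).
\end{multline}

\subsection{The case of a fixed time}

\begin{theorem}\label{thm:mod}
For all $t>0$, $0<\ell\le L/2$ and $u>0$, outside an event of probability $Ce^{-cu^2}$,
\[
\Big|\omega_t(\ell)-\frac{\ell(L-\ell)}{2t}\Big|\le u\sqrt\ell,\qquad
\Big|\Omega_t-\frac{L^2}{8t}\Big|\le u\sqrt L.
\]
\end{theorem}

\begin{proof}
If $t>\tau$, restart the equation at time $t-\tau$. This bounds $\omega_t(\ell)$ and $\Omega_t$ by copies of $\omega_\tau(\ell)$ and $\Omega_\tau$. Since $\ell L/\tau\le\sqrt\ell$ and $L^2/\tau=\sqrt L$, it is enough to treat $t\le\tau$. Let $u\ge1$, and put
\[
r=(2+1/\ell)^{-1},\qquad s=u\sqrt L+\log(1/r).
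\]
Then $r\le\frac12\wedge\sqrt\ell$ and $\ell s/L\le Cu\sqrt\ell$. Below we use a bounded number of increments of $X_t$ between deterministic points at distance $\ell$ or $L$. By \eqref{incr}, outside an event of probability $Ce^{-cu^2}$ they are at most $u\sqrt\ell$ or $u\sqrt L$, respectively, in absolute value.

\emph{Upper bound.} By \eqref{harnack},
\[
h(t,\ell)-h(t,0)\le\frac{\ell(L-\ell)}{2t}+\frac{\ell s}L+u\sqrt\ell+r\qquad\text{for all }\bar h.
\]
The opposite increment is bounded in the same way after a reflection.

\emph{Lower bound.} If $2s>L^2/t$, then $\ell(L-\ell)/(2t)\le\ell s/L$, and $\omega_t(\ell)\ge0$ is enough. Otherwise put $y_1=L/2-st/L$ and $a_k=G_t(0,y_1+kL)$. The ratio $G_t(0,y+L)/G_t(0,y)=G_t(-L,y)/G_t(0,y)$ is nonincreasing in $y$, so $(a_k)$ is log-concave. Moreover
\[
a_{-1}/a_0\le e^{-s+u\sqrt L}=r,\qquad a_1/a_0\le e^{s-L^2/t+u\sqrt L}\le r .
\]
Thus $Z_t(0,y_1)=\sum_ka_k\le(1+4r)a_0$, and
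\[
\omega_t(\ell)\ge\log\frac{Z_t(\ell,y_1)}{Z_t(0,y_1)}\ge\log\frac{G_t(\ell,y_1)}{G_t(0,y_1)}-4r\ge\frac{\ell(L-\ell)}{2t}-\frac{\ell s}L-u\sqrt\ell-4r .
\]

Finally, $\Omega_t\ge\omega_t(L/2)$, while \eqref{harnack} with $s=0$ and $x,\ell\in[0,L]$ gives
\[
\Omega_t\le\frac{L^2}{8t}+\log2+2\osc_{[0,2L]^2}X_t .
\]
We conclude by \eqref{square}, after replacing $u$ by $u/C$.
\end{proof}

\begin{corollary}\label{cor:long}
For $t\ge\tau$,
\[
\E\sup_{\bar h,x}\Big|h(t,x)+\frac t{24}+\frac t{2L}-\log p_t*e^{\bar h}(x)\Big|^2\le\frac{Ct}{\sqrt L}.
\]
\end{corollary}

\begin{proof}
Let $p_t^L$ be the periodized heat kernel. For all $\bar h$ and $x$, the number $h(t,x)-\log p_t*e^{\bar h}(x)$ lies between the minimum and the maximum of $\log(Z_t/p_t^L)$ on $\T_L^2$. By (G3) and \eqref{det}, the oscillation of this function is at most $\Omega_t+\Omega_t'+L^2/(8t)$, where $\Omega'_t$ has the law of $\Omega_t$. Its second moment is thus at most $CL\le Ct/\sqrt L$. So it suffices to treat $\bar h=B$ and $x=0$. This case follows from Theorem \ref{known}.ii--iii and $|\log p_t*e^B|\le\|B\|_\infty$.
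\end{proof}

\subsection{The case of all times at once}

\begin{theorem}\label{thm:path}
Almost surely, for every $T$ there is $K<\infty$ such that \eqref{path1} and \eqref{path2} hold for all $\bar h$, $t\in(0,T]$, $x\in\T_L$ and $0<\ell\le L/2$.
\end{theorem}

\begin{proof}
Here $K$ denotes finite random constants, which may depend on $L$. It suffices to treat $T=1$. For larger $t$, \eqref{path1} follows by iteration, and \eqref{path2} by restarting at a time in $\frac12\Z\cap[t-1,t-\frac12]$.

We first control time increments. For $t+\delta\le1$, the Chapman--Kolmogorov equation gives
\[
X_{t+\delta}(0,0)-X_t(0,0)=\log\int p_v(z)e^{\eta(z)}\dd z,\qquad \eta(z)=X'_\delta(0,z)+X_t(z,0)-X_t(0,0),
\]
where $v=t\delta/(t+\delta)\le\delta$ and $X'$ is a copy of $X$. The logarithm is at most $\int p_v(e^{|\eta|}-1)$ in absolute value. Proposition \ref{key} gives $\|e^{|\eta(z)|}-1\|_q\le C_q(\delta^{1/4}+|z|^{1/2})e^{C_q|z|}$, so the time increment has norm at most $C_q\delta^{1/4}$. By (G3) the same holds for $X_{t+\delta}(x+\delta(x-y)/t,y)-X_t(x,y)$. Together with \eqref{incr}, this yields
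\[
\|X(\mathbf z)-X(\mathbf z')\|_q\le C_qN|\mathbf z-\mathbf z'|^{1/4},\qquad \mathbf z,\mathbf z'\in R_N=[1/N,1]\times[-N,N]^2,
\]
where $\mathbf z=(t,x,y)$. By Kolmogorov's criterion and Borel--Cantelli, for all large $N$ we have $|X(\mathbf z)-X(\mathbf z')|\le N^2|\mathbf z-\mathbf z'|^{1/5}$ whenever $\mathbf z,\mathbf z'\in R_N$ and $|\mathbf z-\mathbf z'|\le1$.

Rounding to a grid of mesh $N^{-15}$ therefore costs at most $C/N$. The grid has polynomially many points in $R_N$. So \eqref{one}, \eqref{incr} and Borel--Cantelli give, on $R_N$ and for all $N\ge2$,
\begin{align}
|X_t(x,y)|&\le K\big(t^{1/4}\log^{1/2}N+t^{1/3}\log^{2/3}N\big),\notag\\
|X_t(x,y)-X_t(x',y)|&\le K\big(\sqrt{|x-x'|\log N}+1/N\big).\label{gridincr}
\end{align}
With $\phi(t)=t^{1/4}\sqrt{\log(2+1/t)}$, the first line implies
\begin{equation}\label{gridone}
|X_t(x,y)|\le K\phi(t)\log(2+|x|+|y|),\qquad t\le1,\quad x,y\in\R .
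\end{equation}
Inserting this into \eqref{weights}, and using that $\phi$ is bounded and $m\ge1$, gives \eqref{path1}.

For \eqref{path2}, use \eqref{harnack} with $x\in[0,L]$ and $s=K_1\log(2+1/\ell)$. By \eqref{gridone}, the values of $X_t$ appearing there are at most $K\log(2+s)\le s/4$ in absolute value, once the random constant $K_1\ge2$ is large. The last term of \eqref{harnack} is then at most $e^{-s/2}\le\ell$, and $\ell s/L\le K\sqrt\ell$. It remains to bound $X_t(x+\ell,y_0)-X_t(x,y_0)$. If $t\ge\ell^2$, apply \eqref{gridincr} with $N=\lceil K(2+1/\ell)^2\rceil$. If $t<\ell^2$, then $|y_0|\le K$, and \eqref{gridone} gives the bound $K\phi(t)\le K\sqrt{\ell\log(2+1/\ell)}$. The opposite increment follows by reflection.
\end{proof}

\section{Loss of memory}

Let $\Delta_{s,t}$ be defined like $\Delta_t$ for solutions started at time $s$. By Birkhoff's theorem \cite{Bir}, the Lipschitz constant of the solution map from $s$ to $t$, for the distance $\osc(h_1-h_2)$, equals $\tanh(\Delta_{s,t}/4)$. Hence
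\begin{equation}\label{birk}
\Delta_{r,t}\le\Delta_{r,s}\tanh(\Delta_{s,t}/4),\qquad \Delta_{r,t}\le\Delta_{s,t},\qquad r<s<t.
\end{equation}
We write $\lambda=\sqrt L$. Theorem \ref{thm:mod} bounds $\Delta_\tau$ by a multiple of $\lambda$, which only gives a contraction factor $1-e^{-C\lambda}$. We show that with probability bounded below the factor is in fact $e^{-c\lambda}$.

\subsection{Synchronization}

\begin{proposition}\label{coal}
There are universal $n\in\mathbb N$ and $c,C>0$ such that $\Prob(\Delta_{(n+1)\tau}\le Ce^{-c\lambda})\ge c$.
\end{proposition}

\begin{proof}
\emph{Step 1: at time $\tau$, all solutions nearly agree on a short interval.} Take $t=\tau$, so that $\chi=L^2/t=\lambda$. For a large constant $A$ put $y_0=AL$ and $\theta=3A/\lambda$, so that $\theta t=3AL$. With probability tending to one as $A\to\infty$, uniformly in $L$,
\[
Q_x^\theta([y_0,\infty))\ge1-e^{-\lambda}\quad\text{and}\quad
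\frac{G(x,y_0)}{G(x+L,y_0)}=\frac{G(x,y_0)}{G(x,y_0-L)}\le e^{-\lambda}\qquad\text{for all }|x|\le L .
\]
Indeed, both quantities are nondecreasing in $x$. The first bound holds at $x=-L$ by Lemma \ref{exit} with $s=A^2\lambda$. At $x=L$ the logarithm of the ratio is $-(A-\frac32)\lambda$ plus an increment of $X$ over a distance $L$, so \eqref{incr} applies.

Let $h^\pm=\log U^{\pm\theta}$, coupled as in Theorem \ref{known}.iv. We combine the bounds above with Lemma \ref{three} and \eqref{compare}, and argue by reflection for $h^-$. Using also Theorem \ref{thm:mod}, we can fix $A$ such that with probability at least $3/4$ we have $\Omega_\tau\le A\lambda$ and
\begin{equation}\label{sandwich}
h^-(x')-h^-(x)-Ce^{-\lambda}\le h(\tau,x')-h(\tau,x)\le h^+(x')-h^+(x)+Ce^{-\lambda}
\end{equation}
for all $\bar h$ and all $-L/4\le x\le x'\le L/4$.

Let $J=[-\delta L,\delta L]$ with $\delta\le1/4$. By Theorem \ref{known}.iv, $h^+-h^-$ is nondecreasing, and its increment over $J$ is stochastically dominated by
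\[
\int_{1-\delta}^{1+\delta}e^{\lambda\gamma(r)}\dd r\Big/\int_0^{1-\delta}e^{\lambda\gamma(r)}\dd r,\qquad \gamma(r)=\sqrt2\,b(r)+6Ar,
\]
where $b$ is a standard bridge of period one. Almost surely $\gamma$ exceeds $\gamma(1)$ somewhere in $(0,1)$. So we can fix $\delta$ such that, with probability at least $3/4$, we have $\gamma\ge\delta+\max_{[1-\delta,1+\delta]}\gamma$ on some interval of length $\delta$ in $[0,1-\delta]$. The ratio is then at most $2e^{-\delta\lambda}$. By \eqref{sandwich}, the event
\[
\mathcal A_1=\big\{\Omega_\tau\le A\lambda,\ \ \osc_J(h_1(\tau)-h_2(\tau))\le Ce^{-\delta\lambda}\ \text{for all }\bar h_1,\bar h_2\big\}
\]
has probability at least $1/2$. It depends only on the noise in $[0,\tau]$.

\emph{Step 2: the subsequent evolution sees almost only $J$.} Let $\rho>0$ be the probability that
\[
\min_{|r|\le\delta/2}b(r)-\max_{\delta\le|r|\le1/2}b(r)\ge3A+1+\log(1/\delta).
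\]
Since $\Delta_\tau\le2\Omega_\tau$, independence and \eqref{birk} give $\Prob(\Delta_{n\tau}>2A\lambda)\le2^{-n}$. Fix $n$ with $2^{-n}\le\rho/2$. At time $n\tau$, the solution started from $B$ has the law of $\lambda b(\cdot/L)$ modulo constants. So with probability at least $\rho/2$ it has the peak just described, and it differs from every $\log Z_{n\tau}(\cdot,y)$ by a function of oscillation at most $2A\lambda$. In that case
\[
\int_{\T_L\setminus J}Z_{n\tau}(z,y)\dd z\le e^{-(A+1)\lambda}\int_JZ_{n\tau}(z,y)\dd z\qquad\text{for all }y .
\]
Put $Z'=Z_{\tau,(n+1)\tau}$. By the time reversal symmetry in (G3), the event
\[
\mathcal A_2=\Big\{\int_{\T_L\setminus J}Z'(x,z)\dd z\le e^{-(A+1)\lambda}\int_JZ'(x,z)\dd z\ \text{ for all }x\Big\}
\]
has probability at least $\rho/2$. It is independent of $\mathcal A_1$. On $\mathcal A_1\cap\mathcal A_2$, every solution satisfies
\[
0\le h((n+1)\tau,x)-\log\int_JZ'(x,z)e^{h(\tau,z)}\dd z\le e^{-\lambda}.
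\]
Hence $\Delta_{(n+1)\tau}\le Ce^{-\delta\lambda}+2e^{-\lambda}$ on this event.
\end{proof}

\begin{theorem}\label{thm:sync}
For all $t>0$, we have $\Prob(\Delta_t>e^{-ct/L})\le Ce^{-ct/\tau}$. Almost surely $t^{-1}\log\Delta_t\to-\kappa_L$, where $\kappa_L$ is deterministic and $c/L\le\kappa_L\le C/L$.
\end{theorem}

\begin{proof}
Divide time into blocks of length $(n+1)\tau$, and call a block good if the event of Proposition \ref{coal} occurs on it. The contraction factor of a good block is at most $\tanh(Ce^{-c\lambda})\le e^{-c'\lambda}$, for a universal $c'>0$ and all $\lambda\ge1$. If $[0,t]$ contains $N\ge1$ good blocks, then \eqref{birk} gives $\Delta_t\le Ce^{-c\lambda N}$. The blocks are independent, so $\Prob(N\le ct/\tau)\le Ce^{-ct/\tau}$. Since $\lambda/\tau=1/L$, the first claim follows for $t\ge C\tau$, and it is trivial for smaller $t$.

Lipschitz constants are submultiplicative, so $\log\tanh(\Delta_{s,t}/4)$ is subadditive. Kingman's theorem and the monotonicity of $\Delta_t$ show that the almost sure limit exists and that
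\[
-\kappa_L=\lim_{t\to\infty}t^{-1}\E\log\tanh(\Delta_t/4).
\]
The first claim gives $\kappa_L\ge c/L$.

For the converse, put $D_t(\mathbf x,\mathbf y)=\det[Z_t(x_i,y_j)]_{i,j=1}^3$ for increasing triples in $[0,L)$. Cyclic permutations of three points are even. So, for mollified noise, the Karlin--McGregor formula on the circle \cite{KM} writes $D_t$ as a Feynman--Kac integral over non-colliding triples of paths. Thus $D_t\ge0$, and Lemma \ref{ehr} applies to it.

Let $I=\prod_{i=0}^2[\frac{iL}3,\frac{iL}3+\frac L{12}]$, let $\mathbf x,\mathbf y\in I$, and let $t_1=\epsilon\tau$ with $\epsilon\le1$. Write $Ld_{ij}$ for the distance from $x_i$ to $y_j$ in $\T_L$, so that $d_{ii}\le1/12$ and $d_{ij}\ge1/4$ for $i\ne j$. By \eqref{tight}, with probability at least $4/5$,
\[
Z_{t_1}(x_i,y_j)=t_1^{-1/2}\exp\Big(-\frac{t_1}{24}-\frac{\lambda d_{ij}^2}{2\epsilon}+O(\lambda)\Big),
\]
with an implied constant independent of $\epsilon$. Fix $\epsilon$ so small that the diagonal term of the determinant is then at least ten times each of the other five. On this event $|\log(L^3D_{t_1})+t_1/8|\le C\lambda$, and Lemma \ref{ehr} gives
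\[
\E\log\big(L^3D_{t_1}(\mathbf x,\mathbf y)\big)\ge-t_1/8-C\lambda .
\]
Now expand $D_{kt_1}$ by the Cauchy--Binet formula, restrict all intermediate triples to $I$, which has volume $(L/12)^3$, and apply Jensen's inequality. For $t=kt_1$ we obtain
\[
\E\log\big(L^3D_t(\mathbf x,\mathbf x)\big)\ge-t/8-Ct/L .
\]

On the other hand, rescale the rows and columns of $[Z_t(x_i,x_j)]$ so that its first row and column consist of ones. All entries then lie in $[e^{-\Delta_t},e^{\Delta_t}]$, and therefore
\[
D_t(\mathbf x,\mathbf x)\le2\Delta_t^2e^{4\Delta_t}\prod_iZ_t(x_i,x_i).
\]
For $t\ge\tau$ we have $\E\Delta_t\le C\lambda$, and Corollary \ref{cor:long} gives $\E\log Z_t(x,x)\le-t/24+o(t)$. Hence $\E\log\Delta_t\ge-Ct/L-o(t)$ along $t=kt_1$. Since $\log\tanh(\Delta/4)\ge\log\Delta-\Delta-C$, this proves $\kappa_L\le C/L$.
\end{proof}

\subsection{The mixing time}

\begin{theorem}
For all $t>0$, we have $1-Ce^{-c\tau/t}\le d(t)\le Ce^{-ct/\tau}$.
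\end{theorem}

\begin{proof}
Suppose that $\osc(\bar h_1-\bar h_2)\le\epsilon\le1$. After adding a constant to $\bar h_2$, the functions $w_i=e^{h_i}$ satisfy $w_1\le w_2\le e^\epsilon w_1$ at all times. For $r\in[0,1]$ put $w(r)=(1-r)w_1(r)+rw_2(r)$. Then $w$ starts from $w_1(0)$, ends at $w_2(1)$, and solves the stochastic heat equation with noise $\xi+g$, where $g=(w_2-w_1)/w\in[0,2\epsilon]$ is adapted. By Girsanov's theorem and Pinsker's inequality, the laws of $w_1(1)$ and $w_2(1)$ are within $\epsilon\lambda$ in total variation.

Apply this at time $t$ to an arbitrary solution and to the solution started from $B$. For $t\ge\tau$, Theorem \ref{thm:sync} gives
\[
d(t+1)\le\Prob(\Delta_t>e^{-ct/L})+\lambda e^{-c\lambda t/\tau}\le Ce^{-ct/\tau}.
\]
Since $\tau\ge1$, this proves the upper bound.

For the lower bound we may assume that $\tau/t$ exceeds a large constant. Choose $e^{\bar h}$ so close to a Dirac mass that
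\[
\osc\log p_t*e^{\bar h}\ge\frac{L^2}{8t}-C\ge\frac{\lambda\tau}{10t}.
\]
By \eqref{tight}, $\osc h(t)\ge\lambda\tau/(20t)$ with probability at least $1-Ce^{-c\tau/t}$. For the Brownian bridge the same event has probability at most $Ce^{-c\tau/t}$.
\end{proof}

\end{document}
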